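\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\B}{\mathcal B}
\newcommand{\En}{\mathcal E}
\newcommand{\MM}{\mathcal M}

\begin{document}
\title{Interchange type and metric characterizations\\ of the moduli of smoothness and convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Banach space has an equivalent norm with modulus of smoothness of power type $q$ exactly when its metric satisfies a certain inequality for products of transpositions. This answers a question of Mendel and Naor. Both this result and their characterization of $p$-convexity are extended to arbitrary moduli. Markov type cannot serve the same purpose: for every $q>1$ we construct a Banach space of Markov type $2$ that is not $q$-smooth.
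\end{abstract}

\tableofcontents

\section{Introduction}

By Ribe's rigidity theorem~\cite{Ribe}, the isomorphic properties of a Banach space that depend only on its finite dimensional subspaces are determined by its metric. The Ribe program, initiated by Bourgain's characterization of superreflexivity~\cite{Bou}, asks for explicit descriptions of these properties in terms of distances. Such descriptions are known for type and cotype; see~\cite{IVV,MN08} and the survey~\cite{Nao12}. This paper treats the moduli of uniform convexity and uniform smoothness.

All Banach spaces below are real. The two moduli of a norm $\|\cdot\|$ are
\begin{align*}
\delta(\e)&=\inf\left\{1-\tfrac12\|x+y\|:\ \|x\|,\|y\|\le 1,\ \|x-y\|\ge\e\right\}&&(0<\e\le2),\\
\rho(\tau)&=\sup\left\{\tfrac12\|x+y\|+\tfrac12\|x-y\|-1:\ \|x\|=1,\ \|y\|\le\tau\right\}&&(\tau>0).
\end{align*}
A space is \emph{$p$-convex} if some equivalent norm satisfies $\delta(\e)\ge c\e^p$, and \emph{$q$-smooth} if some equivalent norm satisfies $\rho(\tau)\le C\tau^q$.

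For a Markov chain $\{X_t\}$, let $\{\widetilde X_t(s)\}$ be a copy that agrees with it up to time $s$ and then continues independently. Lee, Naor and Peres~\cite{LNP} call a metric space $(\MM,d)$ \emph{Markov $p$-convex} if there is a constant $\Pi$ such that, for all chains and all maps $f$ from the state space to $\MM$,
\begin{equation}\label{eq:mconv}
\sum_{k\ge0}\sum_{t\in\Z}\frac{\E\, d\bigl(f(X_t),f(\widetilde X_t(t-2^k))\bigr)^p}{2^{kp}}
\le\Pi^p\sum_{t\in\Z}\E\, d\bigl(f(X_t),f(X_{t-1})\bigr)^p .
\end{equation}
They proved that $p$-convex spaces have this property, and Mendel and Naor proved the converse.

\begin{theorem}[\cite{LNP,MN13}]\label{thm:MN}
For Banach spaces, $p$-convexity and Markov $p$-convexity are equivalent.
\end{theorem}

For later variants of~\eqref{eq:mconv} see~\cite{BG,Esk}. Theorem~\ref{thm:MN} concerns one of the two moduli, and only power functions. Mendel and Naor~\cite[Sec.~7]{MN13} asked for a metric characterization of $q$-smoothness, and noted that it was unclear which finite configurations could witness its failure. To our knowledge the question has remained open. We answer it with the following invariant.

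\begin{definition}\label{def:inter}
An \emph{interchange scheme} in a metric space $(\MM,d)$ consists of a finite set $I$, a map $f:I\to\MM$, and permutations $\sigma_0=\mathrm{id},\sigma_1,\dots,\sigma_n$ of $I$ with $\sigma_k=\sigma_{k-1}\circ(i_k\ j_k)$ for some transpositions $(i_k\ j_k)$. Put
\[
D_i=d\bigl(f(i),f(\sigma_n(i))\bigr),\qquad a_k=d\bigl(f(i_k),f(j_k)\bigr),\qquad b_k=d\bigl(f(\sigma_k(i_k)),f(\sigma_k(j_k))\bigr).
\]
We say that $\MM$ has \emph{interchange type $q$} with constant $K$ if every scheme satisfies
\begin{equation}\label{eq:inter}
\sum_{i\in I}D_i^q\le K^q\sum_{k=1}^n\left(a_k^q+b_k^q\right).
\end{equation}
\end{definition}

Think of $I$ as a set of particles, where particle $i$ starts at its home $f(i)$. At each step two particles trade places. The step is charged for the distance between their homes and for the distance between their current positions. Inequality~\eqref{eq:inter} bounds the total displacement by the total charge.

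\begin{theorem}\label{thm:smooth}
Let $q\in(1,2]$. A Banach space is $q$-smooth if and only if it has interchange type $q$. The least $K$ in~\eqref{eq:inter} equals the dyadic martingale type $q$ constant of the space.
\end{theorem}

The martingale constant is recalled in Section~\ref{sec:smooth}. Interchange type is a strengthening of Enflo type, which corresponds to the scheme on $\{-1,1\}^n$ that interchanges the endpoints of all the edges, one direction after another. As with Enflo type~\cite{Enf}, we prove it by iterating an inequality for four points.

Both characterizations extend to all moduli. Call $\f:[0,\infty)\to[0,\infty)$ an \emph{Orlicz function} if it is convex, strictly increasing and $\f(0)=0$. We say that $\MM$ is \emph{Markov $\f$-convex} if there is $C>0$ such that
\begin{equation}\label{eq:phiconv}
\sum_{k=0}^m\sum_{t=2^k}^{2^m}\E\,\f\left(\frac{d\bigl(f(X_t),f(\widetilde X_t(t-2^k))\bigr)}{C\lambda2^k}\right)\le2^m
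\end{equation}
for every $\lambda>0$, every finite Markov chain $\{X_t\}_{t=0}^{2^m}$, and every $f$ such that almost surely $d(f(X_t),f(X_{t-1}))\le\lambda$ for all $t$. We say that $\MM$ has \emph{interchange type $\f$} if there is $C>0$ such that for every scheme and every $\lambda>0$,
\begin{equation}\label{eq:phiinter}
\sum_{i\in I}\left(\frac{D_i}\lambda-1\right)_+\le\sum_{k=1}^n\left[\f\left(\frac{Ca_k}\lambda\right)+\f\left(\frac{Cb_k}\lambda\right)\right].
\end{equation}
These properties are bi-Lipschitz invariants.

\begin{theorem}\label{thm:moduli}
Let $X$ be a Banach space and $\f$ an Orlicz function.
\begin{enumerate}
\item[(i)] Suppose that $\f(t)/t^2$ is nondecreasing. Then $X$ has an equivalent norm with $\delta(\e)\ge\f(c\e)$ for some $c>0$ if and only if $X$ is Markov $\f$-convex.
\item[(ii)] Suppose that $\f(t)/t^2$ is nonincreasing. Then $X$ has an equivalent norm with $\rho(\tau)\le\f(C\tau)$ for some $C>0$ if and only if $X$ has interchange type $\f$.
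\end{enumerate}
\end{theorem}

The monotonicity assumptions lose no generality, since up to equivalence the moduli themselves satisfy them~\cite{Fig}. For $\f(t)=t^p$, part~(i) derives $p$-convexity from a weakening of~\eqref{eq:mconv} in which the average step is replaced by the largest step. Its proof adapts that of~\cite{MN13}. Linear descriptions of general moduli by martingale inequalities go back to Garling~\cite{Gar}.

\subsection{Markov type does not determine the power type of smoothness}

There was already a natural candidate for a metric form of $q$-smoothness. Following Ball~\cite{Ball}, $\MM$ has \emph{Markov type $q$} if there is a constant $K$ such that
\[
\E\, d(f(Z_n),f(Z_0))^q\le K^qn\,\E\, d(f(Z_1),f(Z_0))^q
\]
for every finite stationary reversible Markov chain $\{Z_s\}$, every $f$ and every $n$. Naor, Peres, Schramm and Sheffield~\cite{NPSS} proved that $q$-smooth spaces have Markov type $q$. A recent preprint of OpenAI~\cite{OAI} answers a question from~\cite{Nao12} by showing that a Banach space with Markov type greater than $1$ is superreflexive, and hence $q$-smooth for \emph{some} $q>1$. We show that the exponents need not agree. In fact the best possible Markov type guarantees no fixed power type of smoothness.

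\begin{theorem}\label{thm:counter}
For every $q>1$ there is a separable Banach space that has Markov type $2$ and is not $q$-smooth.
\end{theorem}

Examples separating the weaker property of Rademacher type from smoothness are classical~\cite{Pis75b,Jam78,PX}. Our space is built from the James tree norm~\cite{Jam74}, using a weighted sum over scales in the spirit of those examples.

In a rooted forest $T$, write $|v|$ for the depth of $v$, and $v\le w$ if $v$ is an ancestor of $w$ or $v=w$. A \emph{segment} is a set $[v,w]=\{v':v\le v'\le w\}$. For $x\in\R^T$ and a segment $\sigma$ put $x(\sigma)=\sum_{v\in\sigma}x_v$, and define
\[
\|x\|_{JT}^2=\sup\Bigl\{\sum_ix(\sigma_i)^2:\ \sigma_1,\sigma_2,\dots\text{ are disjoint segments}\Bigr\}.
\]
A finite forest \emph{has $L$ levels} if all its leaves have depth $L-1$. For a binary tree with $L$ levels, the martingale type $2$ constant of this norm is at least of order $\sqrt L$. Reversible chains behave much better.

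\begin{theorem}\label{thm:JT}
There is a universal constant $C$ with the following property. Let $T$ be a finite forest with $2^k$ levels, let $\{Z_s\}$ be a stationary reversible chain on a finite set $\Omega$, and let $\omega:\Omega\times\Omega\to\R^T$ be antisymmetric. Then for all $n$,
\[
\E\Bigl\|\sum_{s=1}^n\omega(Z_{s-1},Z_s)\Bigr\|_{JT}^2\le(k+2)^Cn\,\E\|\omega(Z_0,Z_1)\|_{JT}^2 .
\]
\end{theorem}

\subsubsection{Overview of the proofs of Theorem~\ref{thm:counter} and Theorem~\ref{thm:JT}}

Martingale inequalities in a Banach space come from a uniformly convex function on its dual. The gradient of such a function is a strongly monotone map. For a reversible chain one can sum by parts against \emph{any} strongly monotone map, whether or not it is a gradient. Our counterexample exploits this difference. Lemma~\ref{lem:mono} gives an explicit strongly monotone map on the probability measures on the leaves of a tree, with constants that are logarithmic in the number of levels.

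In Section~\ref{sec:pot} we use this map to control the decomposition of $\omega$ into a gradient and martingale increments. This yields, in Section~\ref{sec:heavy}, an estimate for the displacement along a branch that carries half of the weight accumulated by the trajectory. In Section~\ref{sec:JTproof} we cut an arbitrary segment into a few such branches and a negligible remainder, which proves Theorem~\ref{thm:JT}. In Section~\ref{sec:space}, geometrically decaying weights absorb the logarithmic losses, while the polynomial growth of martingales survives.

Throughout, $A\lesssim B$ means that $A\le CB$ for a universal constant $C$. A subscript indicates a parameter on which $C$ may depend. We use the convention $0/0=0$.

\section{Interchange type $q$ and $q$-smoothness coincide}\label{sec:smooth}

Let $\e_1,\e_2,\dots$ be independent uniform signs. A \emph{dyadic martingale} in $X$ is a finite sequence $M_k=M_0+\sum_{j\le k}\e_jd_j$, where $d_j\in X$ is a function of $\e_1,\dots,\e_{j-1}$. The \emph{dyadic martingale type $q$ constant} of $X$ is the least $K$ such that $\E\|M_n\|^q\le K^q\sum_k\E\|d_k\|^q$ whenever $M_0=0$. Pisier~\cite{Pis75} proved that it is finite if and only if $X$ is $q$-smooth. Theorem~\ref{thm:smooth} is therefore the case $A(t)=t^q$, $B(t)=K^qt^q$ of the following proposition.

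\begin{proposition}\label{prop:equiv}
Let $A,B:[0,\infty)\to[0,\infty)$ be convex with $A(0)=B(0)=0$. The following are equivalent for a Banach space $X$.
\begin{enumerate}
\item[(a)] Every interchange scheme in $X$ satisfies $\sum_iA(D_i)\le\sum_k\bigl(B(a_k)+B(b_k)\bigr)$.
\item[(b)] Every dyadic martingale with $M_0=0$ satisfies $\E A(\|M_n\|)\le\sum_k\E B(\|d_k\|)$.
\item[(c)] There is an even convex $\Psi:X\to[0,\infty)$ such that $\Psi(0)=0$, $\Psi(x)\ge A(\|x\|)$, and
\begin{equation}\label{eq:Psi}
\frac{\Psi(x+y)+\Psi(x-y)}2\le\Psi(x)+B(\|y\|)\qquad(x,y\in X).
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
(b)$\Rightarrow$(c). Following Pisier~\cite{Pis75}, let $\Psi(x)$ be the supremum of
\[
\E A(\|x+M_n\|)-\sum_k\E B(\|d_k\|)
\]
over all dyadic martingales with $M_0=0$. Then $\Psi$ is even and convex, $\Psi(x)\ge A(\|x\|)$, and $\Psi(0)=0$ by~(b). Taking a first step $\pm y$ and continuing with two arbitrary martingales gives~\eqref{eq:Psi}. The case $x=0$ shows that $\Psi(y)\le B(\|y\|)<\infty$.

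(c)$\Rightarrow$(a). Given $x,x',y,y'\in X$, put $z=\frac12(y+y'-x-x')$ and $w=\frac12(y'-y+x'-x)$. Then $z+w=y'-x$ and $z-w=y-x'$. By~\eqref{eq:Psi} and convexity,
\begin{align*}
\Psi(y'-x)+\Psi(y-x')&\le2\Psi(z)+2B(\|w\|)\\
&\le\Psi(y-x)+\Psi(y'-x')+B(\|x-x'\|)+B(\|y-y'\|).
\end{align*}
Apply this to the homes $x,x'$ and the positions $y,y'$ of the particles $i_k,j_k$. It shows that $\sum_i\Psi\bigl(f(\sigma_k(i))-f(i)\bigr)$ increases by at most $B(a_k)+B(b_k)$ at step $k$. This sum starts at $0$ and ends at a value of at least $\sum_iA(D_i)$.

(a)$\Rightarrow$(b). Let $V=\bigcup_{k<n}\{-1,1\}^k$. Write $d_v=d_k(v)$ for $v\in\{-1,1\}^{k-1}$, and $R=\max_v\|d_v\|$. For $m>n$ set
\[
I=\{-m,\dots,m\}^V\times\{-1,1\}^n,\qquad f(z,\e)=\sum_{v\in V}z_vd_v .
\]
Let $\e^{(k)}$ be $\e$ with its $k$th sign reversed, and let $\{e_v\}$ be the standard basis of $\Z^V$. The map
\[
\iota_k(z,\e)=\bigl(z+\e_ke_{(\e_1,\dots,\e_{k-1})},\ \e^{(k)}\bigr)
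\]
is an involution of $\Z^V\times\{-1,1\}^n$ without fixed points. Our scheme has $n$ rounds. In round $k$ we interchange, in any order, all the pairs $\{i,\iota_k(i)\}$ that are contained in $I$.

We claim that if $\|z\|_\infty\le m-k$, then after round $k$ the particle $i=(z,\e)$ is at $f(i)+M_k(\e)$. Indeed, by induction its partner is, after round $k-1$, at
\[
f(\iota_k(i))+M_{k-1}(\e^{(k)})=f(i)+\e_kd_k(\e)+M_{k-1}(\e).
\]
So if $\|z\|_\infty\le m-n$, then $D_i=\|M_n(\e)\|$, and both distances charged for the interchange of $i$ in round $k$ equal $\|d_k(\e)\|$. Also by induction, every particle is within $kR$ of its home after round $k$. Hence all the charged distances are at most $2nR$.

Split the charge of each interchange equally between its two particles, divide (a) by $|I|$, and let $m\to\infty$. The proportion of particles with $\|z\|_\infty>m-n$ tends to zero, so (b) follows.
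\end{proof}

\section{Arbitrary moduli}

We now prove Theorem~\ref{thm:moduli}. By scaling it suffices to consider $\lambda=1$. We repeatedly use the fact that $K\f(t)\le\f(Kt)$ for $K\ge1$.

\begin{proof}[Proof of Theorem~\ref{thm:moduli}(i)]
Suppose that $\delta(\e)\ge\f(c\e)$. We first show that there is $c'>0$ such that all $x,y$ in the unit ball satisfy
\begin{equation}\label{eq:gap}
\frac{\|x\|^2+\|y\|^2}2-\Bigl\|\frac{x+y}2\Bigr\|^2\ge\f(c'\|x-y\|).
\end{equation}
Let $r=\|x\|\ge s=\|y\|$ and $\e=\|x-y\|>0$. If $r-s\ge\e/2$, the left side is at least $\e^2/16$. This suffices because $\f(t)\le\f(1)t^2$ on $[0,1]$. Otherwise $s>0$ and $\|sx/r-y\|\ge\e/2$, so
\[
\Bigl\|\frac{x+y}2\Bigr\|\le\frac{r+s}2-s\,\delta\Bigl(\frac\e{2s}\Bigr).
\]
The left side of~\eqref{eq:gap} is then at least $s^2\f(c\e/(2s))\ge\f(c\e/2)$.

Extend $f(X_t)$ to be constant for $t\le0$ and for $t\ge2^m$. The vectors $V_{k,t}=2^{-k}(f(X_t)-f(X_{t-2^k}))$ lie in the unit ball, and $V_{k+1,t}=\frac12(V_{k,t}+V_{k,t-2^k})$. By~\eqref{eq:gap},
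\[
\sum_{t\in\Z}\E\,\f\bigl(c'\|V_{k,t}-V_{k,t-2^k}\|\bigr)\le\sum_{t\in\Z}\E\|V_{k,t}\|^2-\sum_{t\in\Z}\E\|V_{k+1,t}\|^2 .
\]
The sum of the right sides over $k$ is at most $2^m$. The vector $2^{-k}\bigl(f(X_t)-f(\widetilde X_t(t-2^k))\bigr)$ is a difference of two vectors, each distributed as $V_{k,t}-V_{k,t-2^k}$. Convexity of $\f$ gives~\eqref{eq:phiconv} with $C=2/c'$.

Conversely, assume~\eqref{eq:phiconv}. We claim that every dyadic martingale in the unit ball satisfies
\begin{equation}\label{eq:cot}
\sum_j\E\,\f\bigl(\|d_j\|/(16C)\bigr)\le1 .
\end{equation}
We may assume that $d_1=0$, by inserting a trivial first step. Let $m$ be the length of the martingale, and view it as a function $M_v$ on the binary tree of depth $m$, with $M_{(v,\pm1)}=M_v\pm d_v$. At each non-leaf vertex toss a fair coin to order its two children. This lists the leaves as $\theta_1,\dots,\theta_{2^m}$. Put
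\[
X_t=(\theta_1,\dots,\theta_t),\qquad f(X_t)=\sum_{s\le t}M_{\theta_s}.
\]
This chain is the iterated form of the random concatenation used in~\cite{MN13}.

Fix $0\le k\le m-2$, an odd multiple $t_0<2^m$ of $2^{k+1}$, and an integer $s\in[2^{k-1},2^k]$. Let $t=t_0+s$. The $2^{k+1}$ leaves that follow time $t_0$ are those below a uniformly distributed vertex $v$ of depth $m-k-1$. The preceding $2^{k+1}$ leaves are those below its sibling. Thus $X_{t-2^k}$ determines $v$ and $f(X_{t_0})$, but reveals none of the coins at or below $v$.

With probability $\frac12$, the two copies that separate at time $t-2^k$ toss different coins at $v$. Conditionally on $X_{t-2^k}$ and on these two coins, the mean of $f(X_t)-f(\widetilde X_t(t-2^k))$ is then $\pm2sd_v$. By Jensen's inequality, the term of~\eqref{eq:phiconv} indexed by $(k,t)$ is at least $\frac12\E\f(\|d_{m-k}\|/C)$. There are at least $2^{m-3}$ such $t$ for each $k$. Hence $\sum_j\E\f(\|d_j\|/C)\le16$, which gives~\eqref{eq:cot}.

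Let $H(x)\in[0,1]$ be the supremum of the left side of~\eqref{eq:cot} over dyadic martingales in the unit ball that start at $x$. Then $H$ is even, and concatenation gives
\[
H\Bigl(\frac{x+y}2\Bigr)\ge\frac{H(x)+H(y)}2+\f\Bigl(\frac{\|x-y\|}{32C}\Bigr).
\]
Being bounded and midpoint concave, $H$ is concave on the open unit ball. It is maximal at $0$ and $2$-Lipschitz on the ball of radius $\frac12$. Put $\Phi(x)=H(0)-H(x)+4\|x\|$. The set $\{\Phi\le1\}$ is the unit ball of a norm $|\cdot|$ with $4\|x\|\le|x|\le6\|x\|$. If $|x|,|y|\le1$, write $z=\frac12(x+y)=|z|w$ with $|w|=1$. Since $\Phi(w)=1$,
\[
\f\Bigl(\frac{\|x-y\|}{32C}\Bigr)\le\Phi(w)-\Phi(z)\le6\|w-z\|\le\frac32(1-|z|).
\]
Thus $|\cdot|$ has the required modulus of convexity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:moduli}(ii)]
We use Proposition~\ref{prop:equiv} with $A(t)=(t-1)_+$. Suppose that $\rho(\tau)\le\f(C\tau)$. Let $\psi(s)=(s-\frac12)_+^2$ for $s\le1$ and $\psi(s)=s-\frac34$ for $s\ge1$, and let $\Psi(x)=\psi(\|x\|)$. The function $\psi$ is convex and $\psi\ge A$. Its derivative is $2$-Lipschitz, takes values in $[0,1]$, and vanishes on $[0,\frac12]$. Therefore
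\begin{align*}
\frac{\Psi(x+y)+\Psi(x-y)}2-\Psi(x)&\le\sup_{r\ge1/2}r\rho\Bigl(\frac{\|y\|}r\Bigr)+\min\{\|y\|^2,\|y\|\}\\
&\le\frac12\f(2C\|y\|)+\frac{\f(\|y\|)}{\f(1)}\le\f(C'\|y\|).
\end{align*}
So (c) holds with $B(t)=\f(C't)$, and~\eqref{eq:phiinter} follows.

Conversely, assume~\eqref{eq:phiinter}, and take $\Psi$ from (c) with $B(t)=\f(Ct)$. Since $A(\|x\|)\le\Psi(x)\le B(\|x\|)$, the function $\Psi$ is continuous and $\{\Psi\le1\}$ is the unit ball of an equivalent norm $|\cdot|$. We have $\|z\|\le2|z|$ and, by convexity, $|z|\le\max\{1,\Psi(z)\}$.

Let $|x|=1$, so that $\Psi(x)=1$, and let $x^*$ be a subgradient of $\Psi$ at $x$. Then $x^*(x)\ge1$ and $|x^*(z)|\le x^*(x)|z|$ for all $z$. For $w\in\ker x^*$ we have $\Psi(x-w)\ge1$, so~\eqref{eq:Psi} gives $|x+w|\le1+2B(\|w\|)$. If $|y|\le\frac12$, write $y=sx+y'$ with $x^*(y')=0$. Then $|s|\le|y|$ and $\|y'\|\le4|y|$, so
\[
|x\pm y|=(1\pm s)\Bigl|x\pm\frac{y'}{1\pm s}\Bigr|\le(1\pm s)\bigl(1+2B(8|y|)\bigr).
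\]
Averaging shows that the modulus of $|\cdot|$ satisfies $\rho(\tau)\le\f(16C\tau)$ for $\tau\le\frac12$. For larger $\tau$ use $\rho(\tau)\le\tau$ and increase the constant.
\end{proof}

\section{Reversible chains in James tree spaces}

This section proves Theorem~\ref{thm:JT}. We write $\|\cdot\|$ for $\|\cdot\|_{JT}$ and $\|\cdot\|_*$ for its dual norm. Fix an integer $\ell\ge2$, and call a tree \emph{admissible} if it has $2^k$ levels for some $0\le k<\ell$. The notation $A\preceq B$ means that $A\le\ell^CB$ for a universal constant $C$. The squared norm is additive over the components of a forest. It therefore suffices to prove the theorem for admissible trees, with $\ell^C$ in place of $(k+2)^C$.

\subsection{Geometry of the norm}\label{sec:geom}

Let $T$ be an admissible tree with root $o$ and $2^k$ levels. For $0\le j\le k$, let $\B_j$ be the partition of $T$ into the \emph{blocks}
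\[
\{v\ge a:\ |v|<|a|+2^j\},\qquad\text{where $2^j$ divides $|a|$,}
\]
and let $\B=\bigcup_j\B_j$. Each block is an admissible tree. A \emph{dyadic segment} is a segment from the root of a block to one of the leaves of that block. Write $x_B$ for the restriction of $x$ to a block $B$, and $[x]_B$ for the maximum of $|x(\sigma)|$ over the root-to-leaf segments $\sigma$ of $B$.

Every segment is a disjoint union of at most $2\ell$ dyadic segments, and disjoint dyadic segments come from distinct blocks. Hence
\begin{equation}\label{eq:blocks}
\|x\|^2\le2\ell\sum_{B\in\B}[x]_B^2,\qquad \sum_{B\in\B}[x]_B^2\le\sum_{B\in\B}\|x_B\|^2\le\ell\|x\|^2 .
\end{equation}

Put $x^v=x([o,v])$, so that $|x^v|\le\|x\|$, and define $x*y\in\R^T$ by $(x*y)^v=x^vy^v$. For $\sigma=[a,b]$ we have $(x*y)(\sigma)=x(\sigma)y^b+(x^a-x_a)y(\sigma)$, and $|x^a-x_a|\le\|x\|$. Therefore
\begin{equation}\label{eq:alg}
\|x*y\|\le2\|x\|\|y\|.
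\end{equation}

A signed measure $\nu$ on the leaves of $T$ acts on $\R^T$ by
\[
\langle\nu,x\rangle=\sum_{\theta\text{ leaf}}\nu_\theta x^\theta=\sum_{v\in T}\nu_vx_v,\qquad\text{where }\nu_v=\sum_{\theta\ge v}\nu_\theta .
\]
In particular $\|\nu\|_*\le\sum_\theta|\nu_\theta|$. We will use the discrete Picone identity
\begin{equation}\label{eq:picone}
(ra-r'a')^2-(a-a')(r^2a-r'^2a')=aa'(r-r')^2 .
\end{equation}

\begin{lemma}\label{lem:mono}
There is a map $F$ from the probability measures on the leaves of $T$ to $\R^T$ such that for all $\nu,\nu'$,
\[
\|F(\nu)\|\le2\ell\qquad\text{and}\qquad\|\nu-\nu'\|_*^2\le\ell\,\langle\nu-\nu',F(\nu)-F(\nu')\rangle .
\]
\end{lemma}

\begin{proof}
Fix $0\le j<k$. If $2^j$ divides $|v|$, let $C_j(v)$ be the possibly empty set of descendants of $v$ at depth $|v|+2^j$, and put
\[
F^j_v=F^j_v(\nu)=\nu_v-\sum_{w\in C_j(v)}\frac{\nu_w^2}{\nu_v}.
\]
For other $v$ put $C_j(v)=\emptyset$ and $F^j_v=0$. Let $F=\sum_{j<k}F^j$.

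We have $0\le F^j_v\le\nu_v$, and $F^j_v\le2(\nu_v-\nu_w)$ for each $w\in C_j(v)$. So the sum of $F^j$ over a segment that starts at $v$ is at most $2\nu_v$. Expanding the square, we get $F^j(\sigma)^2\le4\sum_{v\in\sigma}\nu_vF^j_v$ for every segment $\sigma$. The sum $\sum_{v\in T}\nu_vF^j_v$ telescopes to $\nu_o^2=1$. Thus $\|F^j\|\le2$, which proves the first assertion.

Put $\zeta=\nu-\nu'$ and $\mu=\nu+\nu'$. For $v\le w$ set
\[
b(v,w)=\zeta_w-\frac{\mu_w}{\mu_v}\zeta_v=\frac{2\nu_v\nu'_v}{\nu_v+\nu'_v}\Bigl(\frac{\nu_w}{\nu_v}-\frac{\nu'_w}{\nu'_v}\Bigr).
\]
Using $\zeta_o=0$ and~\eqref{eq:picone},
\begin{align}
\langle\zeta,F^j(\nu)-F^j(\nu')\rangle&=\sum_v\sum_{w\in C_j(v)}\Bigl[\zeta_w^2-\zeta_v\Bigl(\frac{\nu_w^2}{\nu_v}-\frac{\nu_w'^2}{\nu'_v}\Bigr)\Bigr]\notag\\
&=\sum_v\sum_{w\in C_j(v)}\nu_v\nu'_v\Bigl(\frac{\nu_w}{\nu_v}-\frac{\nu'_w}{\nu'_v}\Bigr)^2\ge\sum_v\sum_{w\in C_j(v)}b(v,w)^2.\label{eq:monoj}
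\end{align}

For $w\ne o$, let $2^j$ be the largest power of $2$ that divides $|w|$. Let $\hat w$ be the vertex with $w\in C_j(\hat w)$, and let $B_w\in\B_j$ be the block rooted at $w$. For any $v$, the sequence $v,\hat v,\hat{\hat v},\dots$ ends at $o$, and its other terms are exactly those $w$ for which $v\in B_w$. Telescoping $\zeta/\mu$ along this sequence gives $\zeta_v=\sum_{w:\,v\in B_w}b(\hat w,w)\mu_v/\mu_w$. Hence
\[
\langle\zeta,x\rangle=\sum_{w\ne o}b(\hat w,w)\sum_{v\in B_w}\frac{\mu_v}{\mu_w}x_v .
\]
When $\mu_w>0$, the inner sum is an average of $x(\sigma)$ over the root-to-leaf segments of $B_w$. So its absolute value is at most $[x]_{B_w}$. By Cauchy--Schwarz and~\eqref{eq:blocks}, $\|\zeta\|_*^2\le\ell\sum_{w\ne o}b(\hat w,w)^2$. Now sum~\eqref{eq:monoj} over $j$.
\end{proof}

\subsection{Estimates for potentials}\label{sec:pot}

Fix an irreducible reversible chain on a finite set $\Omega$, with transition matrix $P$ and stationary law $\pi$, and fix $t\ge2$. Start the chain from $\pi$, and before each step send it with probability $1/t$ to an absorbing state $\partial$. We denote the killed chain by $\{Z_s\}$, its natural filtration by $\{\mathcal F_s\}$, and its last time in $\Omega$ by $\tau$. The law of $(Z_0,\dots,Z_\tau)$ is invariant under reversal. We write $\E_z$ for expectation given $Z_0=z$.

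Define symmetric weights on pairs from $\Omega\cup\{\partial\}$ by
\[
c(z,z')=(t-1)\pi(z)P(z,z'),\qquad c(z,\partial)=\pi(z)\qquad(z,z'\in\Omega),
\]
and $c(\partial,\partial)=0$. The expected number of visits to $z\in\Omega$ is $t\pi(z)$, and the killed chain moves from $z$ to $z'$ with probability $c(z,z')/(t\pi(z))$. Unless stated otherwise, functions on $\Omega$ are extended by $0$ at $\partial$. Put
\[
\nabla g(z,z')=g(z')-g(z),\qquad\bar g(z,z')=\frac{g(z)+g(z')}2,\qquad\Delta g(z)=\sum_{z'}c(z,z')\nabla g(z,z').
\]
For a function $G$ of pairs put $\int G=\frac12\sum_{z,z'}c(z,z')G(z,z')$, and let $\En(g)=\int|\nabla g|^2$. These sums include $\partial$. We have
\[
\nabla(gh)=\bar g\nabla h+\bar h\nabla g,\qquad\text{and}\qquad\int\nabla g\,\nabla h=-\sum_\Omega g\,\Delta h\quad\text{if }g(\partial)=0 .
\]

The unique solution of $-\Delta h=t\pi g$ on $\Omega$ is $h(z)=\E_z\sum_{s\le\tau}g(Z_s)$. Call $h$ \emph{superharmonic} if $\Delta h\le0$ on $\Omega$. Such a function is either zero or strictly positive on $\Omega$. For any $h$ that is positive on $\Omega$ and any $\psi:\Omega\to\R$, identity~\eqref{eq:picone} gives the usual Hardy inequality
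\begin{equation}\label{eq:hardy}
\sum_\Omega\psi^2\,\frac{-\Delta h}h=\int\nabla(\psi^2/h)\,\nabla h\le\En(\psi).
\end{equation}

\begin{lemma}\label{lem:grad}
Let $h=(h_\theta)$ be a family of superharmonic functions, not all zero, indexed by the leaves of $T$. Put $H=\sum_\theta h_\theta$ and $\nu=h/H$ on $\Omega$, and let $\nu(\partial)$ be any probability measure on the leaves. Then for every $\psi:\Omega\to\R$,
\[
\int\overline{\psi^2}\,\|\nabla\nu\|_*^2+\sum_\Omega\psi^2\|\Delta\nu\|_*\preceq\En(\psi).
\]
Moreover, $\int\|\nabla h\|_*^2\preceq\En(H)$.
\end{lemma}

\begin{proof}
Denote the two terms on the left by $J_1$ and $J_2$. Fix $z\in\Omega$ and write $r=r(z')=\sqrt{H(z')/H(z)}$. The function $V=-\Delta\sqrt H/\sqrt H$ satisfies
\[
2V(z)=\frac{-\Delta H(z)}{H(z)}+\sum_{z'}c(z,z')(r-1)^2,
\]
and both terms are nonnegative. From $\nabla h=H(z')\nabla\nu+\nu(z)\nabla H$ we obtain
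\[
\Delta\nu(z)=\frac{\Delta h(z)-\nu(z)\Delta H(z)}{H(z)}-\sum_{z'}c(z,z')(r^2-1)\nabla\nu(z,z').
\]
We have $\|\Delta h\|_*\le-\Delta H$, $\|\nabla\nu\|_*\le2$, and $|r^2-1|\le2|r-1|+(r-1)^2$. So for every $\e\in(0,1]$,
\[
\|\Delta\nu(z)\|_*\le\e\sum_{z'}c(z,z')\|\nabla\nu(z,z')\|_*^2+\frac6\e V(z).
\]
By~\eqref{eq:hardy} applied to $\sqrt H$, it follows that
\begin{equation}\label{eq:J2}
J_2\le2\e J_1+\frac6\e\En(\psi).
\end{equation}

Write $F$ for the function $z\mapsto F(\nu(z))$. Lemma~\ref{lem:mono} and summation by parts give
\begin{align*}
J_1\le\ell\int\overline{\psi^2}\langle\nabla\nu,\nabla F\rangle
&=-\ell\sum_\Omega\psi^2\langle\Delta\nu,F\rangle-2\ell\int\bar\psi\,\nabla\psi\,\langle\nabla\nu,\bar F\rangle\\
&\le2\ell^2J_2+4\ell^2\sqrt{J_1\En(\psi)}.
\end{align*}
Together with~\eqref{eq:J2} for $\e=1/(8\ell^2)$, this proves the first assertion. For the second, use $\nabla h=\bar H\nabla\nu+\bar\nu\nabla H$ and take $\psi=H$.
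\end{proof}

Now let $\omega:\Omega\times\Omega\to\R^T$ be antisymmetric, extend it by $0$ to pairs involving $\partial$, and set
\[
Q=\int\|\omega\|^2 .
\]
We use the resolvent decomposition of Kipnis and Varadhan~\cite{KV}. Let $u:\Omega\to\R^T$ solve $\Delta u(z)=\sum_{z'}c(z,z')\omega(z,z')$, and put $\eta=\omega-\nabla u$. Then $\sum_{z'}c(z,z')\eta(z,z')=0$ for $z\in\Omega$. Thus the vectors $\eta(Z_{s-1},Z_s)$ are martingale differences, and $\int\eta\,\nabla g=0$ for every scalar function $g$ with $g(\partial)=0$.

\begin{lemma}\label{lem:corr}
There is a function $\psi\ge\|u\|$ on $\Omega$ with $\En(\psi)\preceq Q$. Moreover, for every $\nu$ as in Lemma~\ref{lem:grad},
\[
\sum_\theta\int\bar\nu_\theta\,|\eta^\theta|^2\preceq Q .
\]
\end{lemma}

\begin{proof}
Let $\psi_T$ minimize $\En$ subject to $\psi_T\ge[u]_T$ on $\Omega$. Then $\mu=-\Delta\psi_T$ is nonnegative, and it vanishes wherever $\psi_T>[u]_T$. For each $z$ choose a leaf $\theta(z)$ and a sign $\e(z)$ with $[u(z)]_T=\e(z)u(z)^{\theta(z)}$. Define measure-valued functions $h^\pm$ by
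\[
-\Delta h^\pm(z)=\mu(z)\mathbf 1_{\{\e(z)=\pm1\}}\delta_{\theta(z)} .
\]
Their total masses satisfy $H^++H^-=\psi_T$, so $\En(H^\pm)\le\sum_\Omega\psi_T\mu=\En(\psi_T)$. By Lemma~\ref{lem:grad},
\[
\En(\psi_T)=\sum_\Omega\mu\,[u]_T=\int\langle\nabla(h^+-h^-),\nabla u\rangle=\int\langle\nabla(h^+-h^-),\omega\rangle\preceq\sqrt{\En(\psi_T)Q}.
\]
Hence $\En(\psi_T)\preceq Q$. The same argument in a block $B$ gives $\psi_B\ge[u]_B$ with $\En(\psi_B)\preceq\int\|\omega_B\|^2$. Let $\psi=(2\ell\sum_B\psi_B^2)^{1/2}$. By~\eqref{eq:blocks}, $\psi\ge\|u\|$ and $\En(\psi)\le2\ell\sum_B\En(\psi_B)\preceq Q$.

Next let $J=\sum_\theta\int\bar\nu_\theta|\nabla u^\theta|^2$. Expanding the identity $\sum_\theta\int\eta^\theta\,\nabla(\nu_\theta u^\theta)=0$ and summing by parts, we find that
\[
J=\sum_\theta\int\bar\nu_\theta\,\omega^\theta\,\nabla u^\theta+\int\langle\nabla\nu,\bar u*\omega\rangle+\frac12\sum_\Omega\langle\Delta\nu,u*u\rangle .
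\]
By~\eqref{eq:alg} and Cauchy--Schwarz,
\[
J\le\sqrt{JQ}+2\Bigl(Q\int\overline{\psi^2}\,\|\nabla\nu\|_*^2\Bigr)^{1/2}+\sum_\Omega\psi^2\|\Delta\nu\|_* .
\]
Lemma~\ref{lem:grad} now gives $J\preceq Q$. Finally, $\sum_\theta\int\bar\nu_\theta|\eta^\theta|^2\le2J+2Q$.
\end{proof}

\subsection{Branches that carry half of the weight}\label{sec:heavy}

Write $S_{m,n}=\sum_{m<s\le n}\omega(Z_{s-1},Z_s)$ and $S=S_{0,\tau}$. The next lemma estimates $S^\theta$ at a leaf $\theta$ that depends on the entire trajectory.

\begin{lemma}\label{lem:heavy}
Let $\kappa$ and $\kappa_\theta$, where $\theta$ ranges over the leaves of $T$, be nonnegative functions on $\Omega$ with $\sum_\theta\kappa_\theta\le\kappa$. Put $W=\sum_{s=0}^\tau\kappa(Z_s)$ and $W_\theta=\sum_{s=0}^\tau\kappa_\theta(Z_s)$. There is a random variable $R\ge0$ with $\E R\le4\E W$ such that
\[
G=\mathbf 1_{\{W>8^{-\ell}R\}}\sum_{\theta:\ W_\theta\ge W/2}|S^\theta|^2\qquad\text{satisfies}\qquad\E G\preceq Q .
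\]
\end{lemma}

\begin{proof}
We may assume that some $\kappa_\theta$ is nonzero. Put $\gamma=1/\ell$, and let $W_{\le m}$ and $W_{\ge m}$ be the parts of the sum $W$ with $s\le m$ and $s\ge m$. Below, a term with a vanishing factor $\kappa_\theta$ or $W_\theta$ is read as zero. Define
\[
g_\theta(z)=\gamma\kappa_\theta(z)\,\E_zW^{\gamma-1},\qquad
h_\theta(z)=\E_z\sum_{m\le\tau}g_\theta(Z_m)=\E_z\sum_{m\le\tau}\gamma\kappa_\theta(Z_m)W_{\ge m}^{\gamma-1}.
\]
Then $-\Delta h_\theta=t\pi g_\theta\ge0$. Let $H$ and $\nu$ be as in Lemma~\ref{lem:grad}, and put
\[
H^*_s=\max_{m\le s}H(Z_m),\qquad H^*=H_\tau^*,\qquad R=(H^*)^\ell .
\]
By concavity, $\gamma\kappa(Z_m)W_{\ge m}^{\gamma-1}\le W_{\ge m}^\gamma-W_{\ge m+1}^\gamma$. So $H(z)\le\E_zW^\gamma$, and hence $H(Z_s)\le\E[W^\gamma\mid\mathcal F_s]$. Doob's maximal inequality gives $\E R\le(\frac\ell{\ell-1})^\ell\,\E W\le4\E W$.

We claim that
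\begin{equation}\label{eq:forward}
\E\Bigl[\frac{\gamma W^{\gamma-1}}{H^*}\sum_\theta\sum_{m\le\tau}\kappa_\theta(Z_m)|S_{m,\tau}^\theta|^2\Bigr]\preceq Q .
\end{equation}
Put $N_{m,n}=\sum_{m<s\le n}\eta(Z_{s-1},Z_s)$, so that $S_{m,\tau}=N_{m,\tau+1}-u(Z_m)$. It suffices to prove~\eqref{eq:forward} with each of these two terms in place of $S_{m,\tau}$.

For $u(Z_m)$, use $W\ge W_{\ge m}$ and $H^*\ge H(Z_m)$. With $\psi$ from Lemma~\ref{lem:corr}, the Markov property and~\eqref{eq:hardy} bound the expectation by
\[
\sum_\Omega\psi^2\,\frac{t\pi\sum_\theta g_\theta}H=\sum_\Omega\psi^2\,\frac{-\Delta H}H\le\En(\psi)\preceq Q .
\]

For $N_{m,\tau+1}$, use $W\ge W_{\le m}$ instead. The weights $\xi_{m,\theta}=\gamma\kappa_\theta(Z_m)W_{\le m}^{\gamma-1}$ are $\mathcal F_m$-measurable, and the expectation is at most $\E Y_{\tau+1}$, where
\[
Y_s=\frac1{H^*_s}\sum_\theta\sum_{m\le s}\xi_{m,\theta}|N_{m,s}^\theta|^2 .
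\]
We have $Y_0=0$, and $Y_s$ is constant from time $\tau+1$ on. Since $H^*_s$ is nondecreasing and $N_{m,\cdot}$ is a martingale starting at zero, on the event $Z_s=z\in\Omega$ we have
\[
\E[Y_{s+1}\mid\mathcal F_s]-Y_s\le\frac1{H(z)}\sum_\theta\Bigl(\sum_{m\le s}\xi_{m,\theta}\Bigr)\sum_{z'}\frac{c(z,z')}{t\pi(z)}|\eta^\theta(z,z')|^2 .
\]
Reversing the path $(Z_0,\dots,Z_s)$, and using $\Pr[\tau\ge s]=t\Pr[\tau=s]$, gives
\[
\sum_{s\ge0}\E\Bigl[\mathbf 1_{\{Z_s=z\}}\sum_{m\le s}\xi_{m,\theta}\Bigr]=t\pi(z)h_\theta(z).
\]
By Fatou's lemma and Lemma~\ref{lem:corr}, we conclude that
\[
\E Y_{\tau+1}\le\sum_\theta\sum_{z\in\Omega}\nu_\theta(z)\sum_{z'}c(z,z')|\eta^\theta(z,z')|^2\le2\sum_\theta\int\bar\nu_\theta|\eta^\theta|^2\preceq Q .
\]
This proves~\eqref{eq:forward}.

Reversal of the trajectory preserves $W$ and $H^*$, so~\eqref{eq:forward} also holds with $S_{0,m}$ in place of $S_{m,\tau}$. Since $S=S_{0,m}+S_{m,\tau}$, we obtain
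\[
\E\Bigl[\frac{\gamma W^{\gamma-1}}{H^*}\sum_\theta W_\theta|S^\theta|^2\Bigr]\preceq Q .
\]
If $W>8^{-\ell}R$ and $W_\theta\ge W/2$, then the coefficient of $|S^\theta|^2$ here is at least $1/(16\ell)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:JT}}\label{sec:JTproof}

Denote the data of the theorem by $\Omega_0,P_0,\pi_0,\omega_0$. We may assume that the chain is irreducible, since it is a mixture of irreducible stationary chains. Let $\beta(n)$ be the $L_2$ norm of the sum of the first $n$ increments. We must show that $\beta(n)^2\preceq n\beta(1)^2$.

\medskip\noindent\emph{Subdividing the chain.}
Let $\Omega$ consist of $\Omega_0$ together with one \emph{edge state} $e=\{z,z'\}$ for each unordered pair with $P_0(z,z')>0$, allowing $z=z'$. From $z$ move to $\{z,z'\}$ with probability $P_0(z,z')$. From $e$ move to a uniformly random element of $e$. This chain is reversible, with $\pi(z)=\frac12\pi_0(z)$ and $\pi(e)=\frac12|e|\pi_0(z)P_0(z,z')$. For $e=\{z,z'\}$ put
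\[
\omega(z,e)=-\omega(e,z)=\tfrac12\omega_0(z,z').
\]
We apply the previous subsections to this chain with $t=4n$. Then $Q\le n\beta(1)^2$.

For $0\le i\le2n$, the event $\{Z_0\in\Omega_0,\ \tau=2i\}$ has probability $\gtrsim1/n$. Conditionally on it, $S$ is distributed as the sum of an independent $\mathrm{Bin}(i,\frac12)$ number of increments of the original chain. For $0\le r\le n$,
\[
\sum_{i\le2n}\Pr\bigl[\mathrm{Bin}(i,\tfrac12)=r\bigr]\ge\Pr\bigl[\mathrm{Bin}(2n,\tfrac12)\ge r\bigr]\ge\tfrac12 .
\]
Since $\beta(n)\le\beta(r)+\beta(n-r)$, it follows that $\beta(n)^2\lesssim\frac1n\sum_{r\le n}\beta(r)^2\lesssim\E\|S\|^2$. It remains to prove that $\E\|S\|^2\preceq Q$.

\medskip\noindent\emph{A single coordinate.}
For $v\in T$ and an edge state $e$, let $p_v(e)=\omega(e,z)_v^2$, which is independent of $z\in e$. Let $p_v=0$ on $\Omega_0$, and put $A_v=\sum_{s\le\tau}p_v(Z_s)$. Since $\|\cdot\|_2\le\|\cdot\|$, we have $\sum_v\E A_v\le2Q$. We claim that
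\begin{equation}\label{eq:ratio}
\E\bigl[S_v^4/A_v\bigr]\lesssim\E A_v .
\end{equation}

We use a forward and a backward martingale, as in~\cite{LZ,NPSS}. Write $S_v=M+M'$, where $M$ collects the steps that leave an edge state and $M'$ those that enter one. By reversal, $(M',A_v)$ has the law of $(-M,A_v)$, so it suffices to treat $M$. Its partial sums $M_s$ form a martingale with $|M_{s+1}-M_s|^2\le p_v(Z_s)$. Let $A_{v,s}=\sum_{m\le s}p_v(Z_m)$. The martingale
\[
N_r=\sum_{s<r}\frac{M_{s+1}-M_s}{A_{v,s}^{1/4}}
\]
has quadratic variation at most $2\sqrt{A_v}$. The Burkholder--Davis--Gundy inequality gives $\E\sup_rN_r^4\lesssim\E A_v$. Abel summation gives $|M|\le2A_v^{1/4}\sup_r|N_r|$, and~\eqref{eq:ratio} follows.

\medskip\noindent\emph{Cutting the segments.}
Put $\kappa_v=\sum_{w\ge v}p_w$ and $W_v=\sum_{w\ge v}A_w$. For each block $B$ with root $a$, apply Lemma~\ref{lem:heavy} to $B$ and $\omega_B$, with $\kappa=\kappa_a$ and with the functions $\kappa_\theta$ for the leaves $\theta$ of $B$. Denote the resulting variables by $R_B$ and $G_B$. By~\eqref{eq:blocks}, $\sum_B\E G_B\preceq Q$.

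Let $L=2^\ell$, which exceeds the number of levels. Fix a trajectory and a family of disjoint segments. Split each segment $\sigma=[a,b]$ of the family into the subsegments
\[
\{v\in\sigma:\ 2^{-i-1}W_a<W_v\le2^{-i}W_a\}\qquad(0\le i<3\ell)
\]
and the remainder $\{v\in\sigma:W_v\le L^{-3}W_a\}$. Split the former into at most $6\ell^2$ dyadic segments in all. Each such dyadic segment $[a',\theta]$, coming from a block $B$, satisfies $W_\theta\ge W_{a'}/2$. Call it \emph{good} if $W_{a'}>L^{-3}R_B$. In that case $S([a',\theta])^2\le G_B$.

Let $U$ be the union, over the whole family, of the remainders and of the dyadic segments that are not good. The sum of $A_v$ over a segment is at most the value of $W$ at its first vertex. Therefore
\[
\sum_{v\in U}A_v\le L^{-3}\Gamma,\qquad\text{where}\quad\Gamma=\sum_{a\in T}W_a+\sum_{B\in\B}R_B .
\]
By Cauchy--Schwarz, $\sum_\sigma S(\sigma)^2\le12\ell^2\sum_BG_B+2L\sum_{v\in U}S_v^2$. Insert the bound $S_v^2\le LA_v+S_v^4/(LA_v)$ and take the supremum over all families. This gives
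\[
\|S\|^2\le12\ell^2\sum_{B\in\B}G_B+\frac{2\Gamma}L+2\sum_{v\in T}\frac{S_v^4}{A_v}.
\]
Each vertex is the root of at most $\ell$ blocks, so $\E\Gamma\le(1+4\ell)\sum_a\E W_a\le5\ell L\sum_v\E A_v$. Together with~\eqref{eq:ratio}, this shows that $\E\|S\|^2\preceq Q$. \qed

\section{A space of Markov type $2$ which is not $q$-smooth}\label{sec:space}

Define the partitions $\B_j$, $j\ge0$, of the infinite binary tree as in Section~\ref{sec:geom}. For a finitely supported vector $x$ on this tree and $\alpha\in(0,1)$, put
\[
N_j(x)^2=\sum_{B\in\B_j}\|x_B\|_{JT}^2,\qquad\qquad\|x\|_{X_\alpha}^2=\sum_{j=0}^\infty4^{-\alpha j}N_j(x)^2 .
\]
Since $\|x\|_2\le N_j(x)\le\|x\|_1$, this defines a norm. Let $X_\alpha$ be the completion. Theorem~\ref{thm:counter} follows from the next statement.

\begin{theorem}\label{thm:Xalpha}
The space $X_\alpha$ has Markov type $2$, and it is not $q$-smooth for any $q>1/(1-\alpha)$.
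\end{theorem}

Let $T$ be a tree with $2^k$ levels. For $0\le j\le k$, let $T^{(j)}$ be the set of $v\in T$ such that $2^j$ divides $|v|+1$. With the induced order it is a forest with $2^{k-j}$ levels. For vectors supported on $T^{(j)}$, the James tree norms of $T$ and of $T^{(j)}$ agree. Indeed, disjoint segments of $T$ restrict to disjoint segments of $T^{(j)}$. Conversely, if two segments of $T$ with endpoints in $T^{(j)}$ meet, then they meet in $T^{(j)}$.

\begin{lemma}\label{lem:decomp}
Fix $\beta>0$, and for $x\in\R^T$ put $D(x)=\sum_{j=0}^k4^{\beta(k-j)}N_j(x)^2$. There are odd maps $x\mapsto x^{(j)}\in\R^{T^{(j)}}$ such that $x=\sum_{j=0}^kx^{(j)}$ and
\[
\|x^{(j)}\|_{JT}^2\lesssim(k-j+1)\,4^{-\beta(k-j)}D(x).
\]
\end{lemma}

\begin{proof}
We use a heavy path decomposition~\cite{ST}. Put $D_v=D(x\mathbf 1_{\{w:\,w\ge v\}})$. If $v_1,v_2,\ldots\ge v$ are pairwise incomparable, then $\sum_iD_{v_i}\le D_v$, because families of segments in the subtrees below the $v_i$ can be combined. Join each non-leaf vertex to a child that maximizes $D_v$, breaking ties by a fixed rule. This partitions $T$ into \emph{heavy paths} that end at leaves, and the partition is the same for $x$ and $-x$. If a heavy path starts at a vertex $a$ with parent $v$, then $D_a\le D_v/2$.

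Define $y^{(j)}$ by moving each entry $x_v$ down its heavy path to the first vertex of $T^{(j)}$ at or below $v$, adding the entries that arrive at the same vertex. Each entry of $y^{(j)}$ is the sum of $x$ over the intersection of a heavy path with a block of $\B_j$, and these segments are disjoint. So, writing $r=k-j$,
\begin{equation}\label{eq:y}
\|y^{(j)}\|_2^2\le4^{-\beta r}D(x),\qquad|y^{(j)}_v|^2\le4^{-\beta r}D_a\quad\text{if the heavy path of $v$ starts at $a$.}
\end{equation}

Put $x^{(k)}=y^{(k)}$, and for $j<k$ put
\[
x^{(j)}=y^{(j)}-y^{(j+1)}=\sum_{v\in T^{(j)}\smallsetminus T^{(j+1)}}y^{(j)}_v(e_v-e_{v'}),
\]
where $v'$ is the next vertex of $T^{(j)}$ on the heavy path of $v$. These vectors sum to $y^{(0)}=x$, and $\|x^{(j)}\|_2^2\le2\|y^{(j)}\|_2^2$. By cancellation, the sum of $x^{(j)}$ over a subsegment of a heavy path equals the sum of at most two of its entries in that subsegment.

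Consider a family of disjoint segments. To estimate $\sum_\sigma x^{(j)}(\sigma)^2$ we may assume that each $\sigma$ starts at a vertex $v_\sigma\in T^{(j)}$. Number the heavy paths that $\sigma$ meets by $i=0,1,\dots$, in order. For $i\ge1$, the $i$th path starts at a vertex $a$ with $D_a\le2^{-i}D_{v_\sigma}$. Use Cauchy--Schwarz for $i\le r$, and the second bound in~\eqref{eq:y} for $i>r$. This gives
\[
x^{(j)}(\sigma)^2\lesssim(r+1)\|x^{(j)}\mathbf 1_\sigma\|_2^2+4^{-\beta r}2^{-r}D_{v_\sigma}.
\]
The forest $T^{(j)}$ has $2^r$ levels, so $\sum_\sigma D_{v_\sigma}\le2^rD(x)$. Summing over $\sigma$ and using~\eqref{eq:y} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Xalpha}]
Let $\{Z_s\}$ be a stationary reversible chain on a finite set $\Omega$, and let $f:\Omega\to X_\alpha$. By density we may assume that the values of $f$ are finitely supported. Put $\omega(z,z')=f(z')-f(z)$, $S=f(Z_n)-f(Z_0)$, and $\beta=\alpha/2$.

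Fix $B\in\B_k$, and decompose the values of $\omega_B$ by Lemma~\ref{lem:decomp}. Each $\omega_B^{(j)}$ is antisymmetric and takes values in the James tree space of a forest with $2^{k-j}$ levels. Theorem~\ref{thm:JT} and the triangle inequality give
\[
\bigl(\E\|S_B\|_{JT}^2\bigr)^{1/2}\lesssim\sum_{r=0}^k(r+2)^{(C+1)/2}2^{-\beta r}\,\bigl(n\,\E D(\omega_B(Z_0,Z_1))\bigr)^{1/2}.
\]
The sum over $r$ is bounded independently of $k$. Squaring and summing over $B\in\B_k$,
\[
\E N_k(S)^2\lesssim_\alpha n\sum_{j\le k}4^{\beta(k-j)}\,\E N_j(\omega(Z_0,Z_1))^2 .
\]
Multiply by $4^{-\alpha k}$ and sum over $k$. Since $\beta<\alpha$, we get $\E\|S\|_{X_\alpha}^2\lesssim_\alpha n\,\E\|\omega(Z_0,Z_1)\|_{X_\alpha}^2$. Thus $X_\alpha$ has Markov type $2$.

Now identify the vertices of the binary tree with finite sequences of signs. Consider the dyadic martingale with $M_0=0$ and
\[
d_i=e_{(\e_1,\dots,\e_{i-1},1)}-e_{(\e_1,\dots,\e_{i-1},-1)} .
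\]
Its increments satisfy $\|d_i\|_{X_\alpha}\lesssim_\alpha1$. Let $n=2^k-1$. The segment from the root to $(\e_1,\dots,\e_n)$ lies in a block of $\B_k$, and the sum of $M_n$ over it equals $n$. Hence $\|M_n\|_{X_\alpha}\ge2^{-\alpha k}n\ge\frac12n^{1-\alpha}$. If $X_\alpha$ is $q$-smooth, Pisier's inequality gives $n^{1-\alpha}=O(n^{1/q})$, so $q\le1/(1-\alpha)$.
\end{proof}

\section{Discussion and open problems}

For metric spaces, interchange type and Markov type are incomparable. Theorem~\ref{thm:counter} gives one direction. For the other, in a Hadamard space the sum of the squared diagonals of a quadrilateral is at most the sum of its squared sides. The argument for (c)$\Rightarrow$(a) in Proposition~\ref{prop:equiv} then gives interchange type $2$ with constant $1$. Yet some Hadamard spaces have no nontrivial Markov type~\cite{Nao14}. We do not know whether Alexandrov spaces of nonnegative curvature have interchange type $2$.

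Markov convexity passes to Lipschitz quotients~\cite{MN13}. The interchange type constant does not, since trees have interchange type $2$ with constant $1$ and every Hamming cube is covered by a tree. Is there a metric characterization of $q$-smoothness that passes to Lipschitz quotients?

Finally, we have not optimized the exponent in Theorem~\ref{thm:JT}. The best constant there is unbounded in $k$, by~\cite{OAI} and the nonreflexivity of the James tree space. Its order of growth remains to be determined.

\end{document}
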